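\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\title{Incomparable subspaces and the ergodicity of non Hilbertian Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\ca}{2^{\N}}
\newcommand{\one}{\mathbf 1}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\spa}{\operatorname{span}}
\newcommand{\pf}{\par\smallskip\noindent{\it Proof : }}
\newcommand{\pff}{\hfill$\Box$\par\smallskip}

\newtheorem{thm}{Theorem}
\newtheorem{lemme}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}

\begin{document}
\maketitle

\begin{abstract}
A Banach space is either isomorphic to a Hilbert space or has a continuum of subspaces, none of which is isomorphic to a complemented subspace of another. In the second case $E_0$ Borel reduces to isomorphism between its subspaces. This proves the conjecture of Ferenczi and Rosendal that every separable non Hilbertian Banach space is ergodic, and answers questions of Godefroy and Johnson.
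\end{abstract}

\section{Introduction.}

We are concerned with the number of essentially different subspaces that a real Banach space must have. Rosendal \cite{r} proved that an infinite dimensional space with no minimal subspace has a continuum of pairwise incomparable subspaces. Here {\em incomparable} means that there is no isomorphic embedding in either direction, and a {\em minimal} space is an infinite dimensional space of which every infinite dimensional subspace contains a copy. That theorem gives no information about spaces that do contain a minimal subspace, for instance a copy of $\ell_2$. We show that when embeddings are required to have complemented range, the only exception is Hilbert space.

\begin{thm}\label{main}
Let $X$ be a Banach space. Either $X$ is isomorphic to a Hilbert space, or $X$ has a continuum of subspaces none of which is isomorphic to a complemented subspace of another.
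\end{thm}

The two alternatives exclude each other. The word ``complemented'' cannot be removed, since any two infinite dimensional subspaces of $\ell_p$ embed into one another. For plain embeddability we obtain the following. A space is {\em Hilbertian} if it is isomorphic to a Hilbert space. Following \cite{crf}, a non Hilbertian space is {\em $d_2$-minimal} if it embeds into each of its non Hilbertian subspaces.

\begin{thm}\label{plain}
A non Hilbertian Banach space contains either a continuum of pairwise incomparable subspaces or a $d_2$-minimal subspace with an unconditional basis.
\end{thm}

A $d_2$-minimal space is minimal unless it contains $\ell_2$, so Rosendal's theorem is a consequence of Theorem \ref{plain}.

By the work of Gowers \cite{g} and of Komorowski and Tomczak-Jaegermann \cite{kt}, a non Hilbertian space has at least two non isomorphic infinite dimensional subspaces. This left the following questions, for which we refer to \cite{crf}.
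\begin{itemize}
\item (Godefroy) How many isomorphism classes of infinite dimensional subspaces can a separable non Hilbertian space have?
\item (Johnson) Can there be exactly two?
\end{itemize}
By Theorem \ref{main} the number is always the continuum. To state the full result we need some terminology.

\subsection{Descriptive set theory.}

We use \cite{ke} for standard facts. The closed subspaces of a separable Banach space form a standard Borel space under the Effros structure. Isomorphism, embeddability and complemented embeddability are analytic relations on it. For $\alpha,\beta\in\ca$, write $\alpha E_0\beta$ if $\alpha(n)=\beta(n)$ for all large $n$. Write $\alpha E_0'\beta$ if, for some $n$, the two sequences agree after $n$ and have the same number of ones up to $n$.

Ferenczi and Rosendal \cite{fr} call a separable space {\em ergodic} if $E_0$ Borel reduces to isomorphism between its subspaces. They conjectured that all separable non Hilbertian spaces are ergodic. We prove this in a strong form.

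\begin{thm}\label{ergodic}
Let $X$ be a separable non Hilbertian Banach space. There is a Borel map $\alpha\mapsto Y_\alpha$ from $\ca$ to the infinite dimensional subspaces of $X$ such that
\begin{itemize}
\item if $\alpha E_0\beta$, then $Y_\alpha$ and $Y_\beta$ are isomorphic;
\item otherwise, $Y_\alpha$ is not isomorphic to a complemented subspace of $Y_\beta$.
\end{itemize}
In particular, $X$ is ergodic.
\end{thm}

Every non Hilbertian space has a separable non Hilbertian subspace, and there is a perfect set of pairwise $E_0$-inequivalent points. So Theorem \ref{ergodic} implies Theorem \ref{main}, and from now on the spaces whose subspaces we study are separable.

Ergodicity was known for hereditarily indecomposable spaces \cite{r}, and more generally for spaces without minimal subspaces \cite{f,fr2} or without $d_2$-minimal subspaces \cite{crf}. It was also known for non Hilbertian spaces that are asymptotically Hilbertian \cite{a}, Orlicz sequence spaces or Kalton--Peck spaces \cite{rk}. Finally, Cuellar Carrera \cite{c} proved it for spaces that are not {\em near Hilbert}, where near Hilbert means having type $p$ and cotype $q$ for all $p<2<q$.

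We rely on \cite{c} and \cite{crf}, and our work is to treat the remaining case of a $d_2$-minimal near Hilbert space. In Section 2 a spectral argument shows that such a space may be assumed to have an unconditional basis. In Section 3 we find four disjointly supported sequences in it whose norms are independent in a suitable sense. In Section 4 we attach these norms to four lines in the plane, and show that the resulting subspaces remember the cross ratio of the lines.

\subsection{Decompositions and distance to Hilbert space.}

Subspaces are closed, $[n]=\{1,\ldots,n\}$, and $|\cdot|$ is the Euclidean norm. We say that $X$ {\em $C$-embeds} into $Y$ if some operator $T\colon X\to Y$ satisfies $\|x\|\leq\|Tx\|\leq C\|x\|$. Finite dimensional decomposition is abbreviated FDD, and $d(E)$ is the Banach--Mazur distance from $E$ to Hilbert space.

A space $Z$ is {\em tight} in an FDD $(F_n)$ if there are intervals $I_1<I_2<\ldots$ such that, for every infinite $A\subset\N$, $Z$ does not embed into $[F_n : n\notin\bigcup_{i\in A}I_i]$. The next statement consists of the two dichotomies of \cite{crf}, applied to the family of non Hilbertian spaces.

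\begin{thm}\label{dich}
{\em (Cuellar Carrera, de Rancourt, Ferenczi)} Let $X$ be non Hilbertian.
\begin{itemize}
\item[(a)] $X$ has a non Hilbertian subspace which either has an unconditional FDD or contains no topological direct sum of two non Hilbertian subspaces.
\item[(b)] $X$ has a non Hilbertian subspace which either is $d_2$-minimal or has an FDD in which every non Hilbertian space is tight.
\end{itemize}
\end{thm}

From \cite{c} we need the fact that spaces which are not near Hilbert satisfy the Cantorized-Enflo criterion, together with the lemma proved there on complementably universal spaces. These give:

\begin{thm}\label{cuellar}
{\em (Cuellar Carrera)} If $X$ is not near Hilbert, it contains vectors $z_{j,\epsilon}$ ($j\in\N$, $\epsilon=0,1$), admitting biorthogonal functionals, with the following property. For $t\in\ca$ put $X_t=[z_{j,t(n)} : n\in\N,\ 2^n\leq j<2^{n+1}]$. Then for every separable $W$ there are only countably many $t$ such that $X_t$ is isomorphic to a complemented subspace of $W$.
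\end{thm}

For an operator $u$ defined on $\ell_2$ or $\ell_2^n$, let $\pi_2(u)$ be its $2$-summing norm, and put $\sigma(u)=(\sum_i\|ue_i\|^2)^{1/2}$. Thus $\sigma\leq\pi_2$. For finite dimensional $E$ we have
\begin{equation}\label{kwapien}
d(E)=\sup\big\{\pi_2(u)/\sigma(u) : n\in\N,\ 0\neq u\colon\ell_2^n\to E\big\}.
\end{equation}
The inequality $\geq$ holds because $\pi_2=\sigma$ for operators into Hilbert space. The inequality $\leq$ follows from Kwapie\'n's criterion (\cite{kw}, see also Chapter 2 of \cite{p}): $d(E)\leq L$ provided $\sum_j\|\sum_ia_{ji}x_i\|^2\leq L^2\sum_i\|x_i\|^2$ for all $x_i\in E$ and all orthogonal matrices $(a_{ji})$.

We also use the following remark. Suppose $E_k\subset X$ are finite dimensional and $d(E_k)\to\infty$. Then $d(E_k\cap W)\to\infty$ for each finite codimensional $W\subset X$. So Mazur's construction of basic sequences gives:
\begin{itemize}
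\item[$(*)$] There are $k_1<k_2<\ldots$ and $F_m\subset E_{k_m}$ such that $d(F_m)\to\infty$ and $(F_m)$ is an FDD of its closed span, with coordinate projections of norm at most $4$.
\end{itemize}
In particular, a non Hilbertian space has a non Hilbertian subspace of infinite codimension.

\section{Incomparable and $d_2$-minimal subspaces.}

The first two lemmas are not new. The first is the relative version of the classical fact that minimal spaces are uniformly minimal (compare \cite{crf}). The second is what Rosendal's proof in \cite{r} for meagre equivalence relations really gives.

\begin{lemme}\label{uniform}
If $X$ is $d_2$-minimal, there is $C$ such that $X$ $C$-embeds into each of its non Hilbertian subspaces.
\end{lemme}

\pf Suppose not. Every non Hilbertian subspace contains a copy of $X$. Hence it contains, for each $C$, a non Hilbertian subspace into which $X$ does not $C$-embed. Let $c(r)$ be such that two subspaces of a Banach space having the same codimension, at most $r$, are always $c(r)$-isomorphic.

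Choose inductively non Hilbertian $Z_1\supset Z_2\supset\ldots$, each of infinite codimension in the preceding one, and finite dimensional $F_k\subset Z_k$ with $d(F_k)\geq k$. Do this so that $X$ does not $k\,c(\dim G_k)$-embed into $Z_k$, where $G_k=F_1+\ldots+F_{k-1}$.

The closed span $Z$ of the $F_k$ is non Hilbertian, so $X$ $k$-embeds into $Z$ for some $k$. Since $Z\subset Z_{k+1}+G_{k+1}$, it has infinite codimension in $Z_k+G_k$. So $Z$ lies in a subspace of $Z_k+G_k$ with the same codimension as $Z_k$, and therefore $c(\dim G_k)$-embeds into $Z_k$. This contradicts the choice of $Z_k$.\pff

\begin{lemme}\label{meagre}
Let $R\subset\ca\times\ca$ be meagre. There is a continuous $f\colon\ca\to\ca$ such that $f(\alpha)E_0'f(\beta)$ if $\alpha E_0\beta$, and $(f(\alpha),f(\beta))\notin R$ otherwise.
\end{lemme}

\pf Take decreasing symmetric dense open sets $D_n$ whose intersection misses $R$. We choose non empty finite words $b_n^0,b_n^1$, of equal length and with equally many ones, with the following property. Every pair of sequences beginning with $b_1^{s_1}\ldots b_{n-1}^{s_{n-1}}b_n^0$ and $b_1^{t_1}\ldots b_{n-1}^{t_{n-1}}b_n^1$ respectively belongs to $D_n$. At stage $n$ there are finitely many pairs $(s,t)$. We deal with them in turn by extending the two words, and at the end pad the words to equalise their lengths and numbers of ones. Put $f(\alpha)=b_1^{\alpha(1)}b_2^{\alpha(2)}\ldots$\pff

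We now exclude the second case of Theorem \ref{dich}(a) for $d_2$-minimal spaces. The model is the spectral proof by Gowers and Maurey \cite{gm} that a hereditarily indecomposable space is not isomorphic to a proper subspace. The approximate eigenspaces found there could be Hilbertian. To prevent this we let the operator act on a space of $2$-summing operators.

\begin{prop}\label{sum}
A $d_2$-minimal space $X$ contains a topological direct sum of two non Hilbertian subspaces. Consequently $X^n$ embeds into $X$ for every $n$.
\end{prop}

\pf Take $(F_m)$ in $X$ as in $(*)$, and an embedding $T\colon X\to[F_{2m}]_m$, which we regard as an operator on $X$.

Let $\Pi$ be the $\pi_2$-closure of the operators $\ell_2\to X$ that vanish on all but finitely many $e_i$. Let $\mathcal B$ be the space of bounded sequences $(u_k)$ in $\Pi$ with $\sigma(u_k)\to0$, modulo those with $\pi_2(u_k)\to0$. It is a Banach space under the norm $\limsup_k\pi_2(u_k)$. The operator $\widetilde T(u_k)=(Tu_k)$ on $\mathcal B$ is bounded and bounded below.

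However, $\widetilde T$ is not onto. Indeed, by (\ref{kwapien}) there are $u_k\in\Pi$ with range in $F_{2k+1}$ such that $\pi_2(u_k)=1$ and $\sigma(u_k)\to0$. For any $v\in\Pi$ and $x\in\ell_2$ we have $\|u_kx\|\leq4\|u_kx-Tvx\|$, so $\pi_2(u_k-Tv)\geq1/4$.

Thus $\widetilde T-\lambda$ is invertible for large $|\lambda|$, but not for $\lambda=0$. A limit of invertible operators that is bounded below is invertible. By connectedness of the two half lines, there are therefore real numbers $\lambda_-<0<\lambda_+$ such that neither $\widetilde T-\lambda_-$ nor $\widetilde T-\lambda_+$ is bounded below.

Let $\lambda$ be one of these numbers and put $R=T-\lambda$. For every $0<\varepsilon<1$ there are $n$ and $u\colon\ell_2^n\to X$ with
\begin{equation}\label{eigen}
\pi_2(u)=1,\qquad\sigma(u)<\varepsilon,\qquad\pi_2(Ru)<\varepsilon.
\end{equation}
It follows that $R$ is not bounded below on any finite codimensional subspace. For otherwise $\|x\|\leq L(\|Rx\|+\|Px\|)$ for some $L$ and some finite rank projection $P$. Then (\ref{kwapien}) and (\ref{eigen}) give $1\leq L(1+d(PX)\|P\|)\varepsilon$ for all $\varepsilon$, which is absurd. So $R$ has arbitrarily small norm on suitable infinite dimensional subspaces (\cite{lt}, Proposition 2.c.4).

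Fix $\varepsilon$ and $u$ as in (\ref{eigen}). Choose an infinite dimensional $W$ such that $\|R|_W\|\leq\varepsilon$ and $\|y\|\leq2\|y+z\|$ for all $y\in u(\ell_2^n)$ and $z\in W$. By Dvoretzky's theorem there is $h\colon\ell_2^n\to W$ with $|x|\leq\|hx\|\leq2|x|$. By Pietsch's domination theorem there is $w\colon\ell_2^n\to\ell_2^n$ with $\sigma(w)\leq\varepsilon$ and $\|Rux\|\leq|wx|$ for all $x$. Put
$$v=u+\varepsilon^{-1/2}hw.$$
Then $\|ux\|\leq2\|vx\|$, and hence $\varepsilon^{-1/2}|wx|\leq3\|vx\|$. We deduce that $\pi_2(v)\geq1/2$ and
$$\|Rvx\|\leq(1+2\sqrt\varepsilon)|wx|\leq9\sqrt\varepsilon\,\|vx\|.$$
Also $\sigma(v)\leq3\sqrt\varepsilon$. So the range $E$ of $v$ satisfies $d(E)\geq1/(6\sqrt\varepsilon)$ and $\|R|_E\|\leq9\sqrt\varepsilon$.

Let $\delta=(\lambda_+-\lambda_-)/4$. Apply $(*)$ to a sequence of such spaces $E_k$ with $\sum_k\|R|_{E_k}\|\leq\delta/4$. Doing this for both values of $\lambda$, we obtain non Hilbertian subspaces $Y_+$ and $Y_-$ with $\|(T-\lambda_\pm)|_{Y_\pm}\|\leq\delta$. For unit vectors $y_\pm\in Y_\pm$,
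$$\|(T-\lambda_-)(y_+-y_-)\|\geq\lambda_+-\lambda_--2\delta=2\delta.$$
So the two unit spheres are at positive distance, and $Y_++Y_-$ is a topological direct sum. As $X$ embeds into both summands, $X^2$ embeds into $X$, and so does $X^n$.\pff

From here we reach an unconditional basis by the route taken in \cite{crf}.

\begin{lemme}\label{basis}
A $d_2$-minimal space $X$ has a $d_2$-minimal subspace with an unconditional basis.
\end{lemme}

\pf All non Hilbertian subspaces of $X$ are $d_2$-minimal, so it is enough to find one with an unconditional basis. By Proposition \ref{sum} and Theorem \ref{dich}(a), there is one with an unconditional FDD. Its tails are non Hilbertian. So we can regroup the FDD into an unconditional decomposition $(X_l)_{l\in\N}$ in which every $X_l$ is non Hilbertian.

If some sequence of unit vectors $x_l\in X_l$ spans a non Hilbertian space, we are done. Otherwise every such sequence, being unconditional, is equivalent to the basis of $\ell_2$. Then for arbitrary $x_l\in X_l$ the series $\sum x_l$ converges exactly when $\sum\|x_l\|^2<\infty$. By the closed graph theorem $[X_l]_l$ is isomorphic to the $\ell_2$-sum of the $X_l$. By Lemma \ref{uniform}, $\ell_2(X)$ then embeds into $X$.

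For non zero $x_1,\ldots,x_n\in X$ and Rademacher functions $r_i$, the sequence $(r_ix_i)$ is $1$-unconditional in $L_2(\{-1,1\}^n;X)$, a space isometric to $\ell_2^{2^n}(X)$. By \cite{kw}, $X$ fails type $2$ or cotype $2$. So these sequences, once normalised, are not uniformly equivalent to orthonormal ones. Placing countably many of them side by side in $\ell_2(X)$ gives an unconditional basic sequence with non Hilbertian span.\pff

Theorem \ref{plain} follows from Lemma \ref{basis} and the next lemma, which is the usual passage from tightness to $E_0$ (see \cite{fr2,crf}).

\begin{lemme}\label{tight}
Suppose $X$ is non Hilbertian and has no $d_2$-minimal subspace. Then there is a Borel family $(Y_\alpha)_{\alpha\in\ca}$ of infinite dimensional subspaces of $X$ such that $Y_\alpha$ and $Y_\beta$ are isomorphic if $\alpha E_0\beta$ and incomparable otherwise.
\end{lemme}

\pf Take the FDD $(F_n)$ given by Theorem \ref{dich}(b). List bases of $F_1,F_2,\ldots$ one after another as $(f_i)$, and put $Z_t=[f_i : t(i)=1]$. This is a Borel family, and $tE_0's$ implies $Z_t\cong Z_s$.

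Each set $\{t : d(Z_t)>k\}$ is open and dense, so $Z_t$ is non Hilbertian for comeagrely many $t$. Fix such a $t$ and intervals $I_i$ witnessing that $Z_t$ is tight. Comeagrely many $s$ omit, for infinitely many $i$, all the basis vectors of the spaces $F_n$ with $n\in I_i$. For these $s$, $Z_t$ does not embed into $Z_s$. By the Kuratowski--Ulam theorem, the analytic set of pairs $(t,s)$ such that $Z_t$ is Hilbertian or embeds into $Z_s$ is meagre. Apply Lemma \ref{meagre} to this set and let $Y_\alpha=Z_{f(\alpha)}$.\pff

\section{Quadruples of lattice norms.}

A {\em lattice norm} on a countable set $I$ is a norm on $c_{00}(I)$ for which the unit vectors $e_i$ are $1$-unconditional. In a space with a $1$-unconditional basis, a {\em disjoint family} is a family $(x_i)_{i\in I}$ of non zero vectors with finite, pairwise disjoint supports. It {\em induces} the lattice norm $a\mapsto\|\sum a_ix_i\|$ on $I$.

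\begin{defi}
Lattice norms $N_1,\ldots,N_4$ on $I$ are {\em $K$-dependent} if $I$ can be partitioned into possibly empty sets $I_1,\ldots,I_4$ such that, for each $j$,
$$N_j(a)\leq K\max_{l\neq j}N_l(a)\quad\text{whenever $a$ is supported in }I_j.$$
\end{defi}

In $\ell_2$ the norms induced by any four disjoint families are $1$-dependent. The purpose of this section is to prove:

\begin{prop}\label{four}
Let $X$ be a $d_2$-minimal near Hilbert space with a $1$-unconditional basis. For every $K\geq1$ there are four disjoint families in $X$, indexed by the same finite set, whose induced norms are not $K$-dependent.
\end{prop}

No disjointness is required between the different families. For the rest of the section we suppose that the proposition fails for $X$ and some fixed $K$.

By compactness of $[4]^I$, the norms induced by four disjoint families with a countably infinite index set $I$ are then also $K$-dependent. Call a lattice norm on a finite set {\em admissible} if it is a pointwise limit of norms induced by disjoint families in $X$. A finite set has finitely many partitions, so any four admissible norms on the same set are $K$-dependent.

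Let $C$ be the constant of Lemma \ref{uniform}. As $X$ is near Hilbert, for $1<p<2<q<\infty$ there are constants $D_p,D_q$ such that all finite disjoint families satisfy
\begin{equation}\label{pq}
D_q^{-1}\Big(\sum\|x_i\|^q\Big)^{1/q}\leq\Big\|\sum x_i\Big\|\leq D_p\Big(\sum\|x_i\|^p\Big)^{1/p}.
\end{equation}
In particular, normalised block sequences are weakly null. Lemma \ref{uniform} and the Bessaga--Pe\l czy\'nski selection principle therefore give:
\begin{itemize}
\item[$(**)$] Let $(x_i)$ be a normalised block sequence and $(z_k)$ a disjoint sequence with non Hilbertian span. There are an infinite $A\subset\N$ and a block sequence $(x'_i)_{i\in A}$ of $(z_k)$ with $\|\sum a_ix_i\|\leq\|\sum a_ix_i'\|\leq2C\|\sum a_ix_i\|$ for all $a\in c_{00}(A)$.
\end{itemize}

The first consequence of dependence is that an array cannot be large in one direction and small in the other.

\begin{lemme}\label{array}
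Let $M$ be an admissible norm on $[n]\times[n^3]$, let $N$ be a lattice norm on $[n]$, and let $0\neq s\in\R^n$. Suppose that
$$M\Big(\sum_ca_ce_{c,l}\Big)\geq N(a)\qquad\text{and}\qquad M\Big(\sum_ks_ke_{c,l_k}\Big)\leq L,$$
the first for all $a$ and $l$, the second for all $c$ and all distinct $l_1,\ldots,l_n$. Then $N(s)\leq4KL$.
\end{lemme}

\pf A norming functional for $s$ gives a probability $\nu$ on $[n]$ with $N(s\one_S)\geq N(s)\nu(S)$ for all $S\subset[n]$. Identify $[n^3]$ with $[n]^3$. Let $N_j$ be the admissible norm on $[n]^4$ obtained from $M$ through the bijection $i\mapsto(i_j,(i_l)_{l\neq j})$.

In a partition witnessing $K$-dependence, some $I_j$ has $\nu^{\otimes4}$-measure at least $1/4$. By Fubini's theorem it meets some line in direction $j$ in a set $S$ with $\nu(S)\geq1/4$. Let $a$ be the vector $s\one_S$ placed on that line. Then $N_j(a)\geq N(s)/4$, while $N_l(a)\leq L$ for $l\neq j$.\pff

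\begin{lemme}\label{spreading}
There is $C_0$ such that every spreading model $N$ of a normalised block sequence in $X$ satisfies $N(s)\leq C_0|s|$ for all $s\in c_{00}$.
\end{lemme}

\pf It suffices to find a constant for each spreading model separately. Indeed, suppose $(x_i^k)_i$ generates a spreading model requiring a constant larger than $4^k$. Form $x_i=\sum_{k=1}^i2^{-k}x^k_{n(i,k)}$, choosing the indices so that all the summands are successive. A subsequence of the normalised $x_i$ generates a spreading model that admits no constant.

So suppose that a normalised block sequence $(x_i)$ generates a spreading model $N$ with $\sup_sN(s)/|s|=\infty$. Then every subsequence of $(x_i)$ has non Hilbertian span. Split $(x_i)$ into infinitely many subsequences. Apply $(**)$ successively, with each of them in the role of $(z_k)$, and diagonalise. After replacing $(x_i)$ by a subsequence, we obtain a disjoint family $(x_{i,l})_{l\leq i}$ such that, for each $l$ and all finitely supported coefficients,
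$$\Big\|\sum_{i\geq l}y_ix_i\Big\|\leq\Big\|\sum_{i\geq l}y_ix_{i,l}\Big\|\leq2C\Big\|\sum_{i\geq l}y_ix_i\Big\|.$$
Put $x_{i,l}=0$ for $l>i$. For $y=\sum y_ix_i\in\spa(x_i)$ and $a\in c_{00}$, write $y\otimes a=\sum_{i,l}y_ia_lx_{i,l}$.

Fix $n$ and $s\in\R^n$ with $|s|=1$, and choose $1<p<2$ with $\|s\|_p\leq2$. We shall bound $N(s)$ in terms of $K$ and $C$ alone, which will be a contradiction.

Let $\mathcal U$ be a non principal ultrafilter on $\N$. For $A\in\mathcal U$ let $\mathcal T_A$ be the pointwise closure of the set of functions $a\mapsto\|y\otimes a\|$ on $c_{00}$, where $y$ ranges over the unit vectors of $\spa(x_i)_{i\in A}$. These sets are compact and downwards directed, so $\mathcal T=\bigcap_A\mathcal T_A$ is non empty. By (\ref{pq}), each $\tau\in\mathcal T$ is a lattice norm on $\N$ with
$$\|a\|_\infty\leq\tau(a)\leq2CD_p\|a\|_p.$$
We record three facts, in which all vectors are non zero and $L\geq1$.

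(i) {\em If $\tau(a)\leq L\tau(b)$ for all $\tau\in\mathcal T$, then there is $A\in\mathcal U$ with $\|y\otimes a\|\leq2L\|y\otimes b\|$ for all $y\in\spa(x_i)_{i\in A}$.} Otherwise the closed set $\{\tau : \tau(a)\geq2L\tau(b)\}$ would meet every $\mathcal T_A$, and hence $\mathcal T$.

(ii) {\em Given $a_1,\ldots,a_4$, there is $j$ with $\tau(a_j)\leq K\max_{l\neq j}\tau(a_l)$ for all $\tau\in\mathcal T$.} For large $i_0$, the four families $(x_i\otimes a_j)_{i\geq i_0}$ are disjoint families. Their norms are $K$-dependent, and one piece of the partition belongs to $\mathcal U$.

(iii) {\em There are no $a_1,\ldots,a_4$ and $\tau_1,\ldots,\tau_4\in\mathcal T$ such that}
$$\tau_j(a_l)\leq L\tau_j(a_j)\quad(l>j),\qquad\tau_j(a_l)\leq(2KL)^{-4}\tau_j(a_j)\quad(l<j).$$
For then the vectors $a_j'=(2KL)^{-j}a_j$ would satisfy $\tau_j(a_l')\leq\tau_j(a_j')/(2K)$ whenever $l\neq j$, contrary to (ii).

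Now let $B_t$ be the set of $a\in c_{00}$ supported after $t$ with $\|a\|_p\leq1$, and put
$$m_t(\tau)=\sup_{a\in B_t}\tau(a).$$
This number lies in $[1,2CD_p]$ and is non increasing in $t$. Set $K_1=6(4K)^4$ and $K_2=K_1(8KK_1)^4$. Note that these constants do not depend on $p$.

\smallskip
{\em Claim 1. For each $t$ there is $b_t\in B_t$ with $m_t(\tau)\leq K_1\tau(b_t)$ for all $\tau\in\mathcal T$.}

Suppose not. We choose $\tau_j\in\mathcal T$, and then $a_j\in B_t$ with $\tau_j(a_j)\geq m_t(\tau_j)/2$, for $j=1,\ldots,4$. We take the $a_j$ with non negative coordinates. Let $\tau_1$ be arbitrary. For $j>1$ the vector $b=\frac13\sum_{l<j}a_l$ lies in $B_t$, so we can take $\tau_j$ with $m_t(\tau_j)>K_1\tau_j(b)$. For $l<j$ we then have
$$\tau_j(a_l)\leq3\tau_j(b)\leq6\tau_j(a_j)/K_1.$$
Also $\tau_j(a_l)\leq2\tau_j(a_j)$ for every $l$. This contradicts (iii) with $L=2$.

\smallskip
{\em Claim 2. There is $t$ with $m_t(\tau)\leq K_2m_{t'}(\tau)$ for all $t'>t$ and all $\tau\in\mathcal T$.}

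Otherwise choose, for each $t$, some $t'>t$ and $\tau^t\in\mathcal T$ with $m_{t'}(\tau^t)<m_t(\tau^t)/K_2$. Along some infinite set of $t$, the numbers $m_r(\tau^t)$ converge for every $r$, say to $f(r)$. The sequence $f(r)$ is non increasing, with limit $\gamma\geq1$. Take $r_1$ with $f(r_1)<2\gamma$. Given $r_1,\ldots,r_j$, take $t_j\geq r_j$ in that infinite set so large that $\tau_j=\tau^{t_j}$ satisfies
$$\gamma/2<m_{r_l}(\tau_j)<2\gamma\qquad(l\leq j),$$
and put $r_{j+1}=t_j'$. Let $a_j=b_{r_j}$ for $j\leq4$. For $l<j$ we get
$$\tau_j(a_l)\leq m_{r_l}(\tau_j)\leq4m_{r_j}(\tau_j)\leq4K_1\tau_j(a_j),$$
and for $l>j$,
$$\tau_j(a_l)\leq m_{t_j'}(\tau_j)\leq m_{r_j}(\tau_j)/K_2\leq(8KK_1)^{-4}\tau_j(a_j).$$
Reversing the numbering, we contradict (iii) with $L=4K_1$.

\smallskip
Take $t$ as in Claim 2 and put $K_3=K_1K_2$. Among the vectors $b_{t'}$ with $t'>t$, choose disjointly supported $g_1,\ldots,g_{n^3}$. Then $\tau(g_l)\leq m_t(\tau)\leq K_3\tau(g_l)$ for all $l$ and $\tau$. Moreover, $\sum_ks_kg_{l_k}\in2B_t$ for distinct $l_1,\ldots,l_n$. Applying (i) finitely many times, we find $A\in\mathcal U$, lying beyond the supports of the $g_l$, such that
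$$\|y\otimes g_1\|\leq2K_3\|y\otimes g_l\|,\qquad\Big\|\sum_ks_k\,y\otimes g_{l_k}\Big\|\leq4K_3\|y\otimes g_1\|$$
for all $y\in\spa(x_i)_{i\in A}$, all $l$ and all distinct $l_1,\ldots,l_n$.

The disjoint sequence $(x_i\otimes g_1)_{i\in A}$ is equivalent to $(x_i)_{i\in A}$, so its span is non Hilbertian. Apply $(**)$ to it and take $n$ distant terms of the resulting block sequence. This gives disjointly supported non zero $y_1,\ldots,y_n\in\spa(x_i)_{i\in A}$ with
$$\|y_c\otimes g_1\|\leq2C,\qquad\Big\|\sum_cs_c\,y_c\otimes g_1\Big\|\geq N(s)/2.$$
Lemma \ref{array} now applies to the norm induced by $(y_c\otimes g_l)_{c,l}$, with the lower bound $a\mapsto\|\sum_ca_c\,y_c\otimes g_1\|/(2K_3)$ and with $L=8CK_3$. It yields $N(s)\leq128\,CKK_3^2$, as required.\pff

Call a lattice norm on a countable set {\em asymptotic} if its restriction to each finite subset is a pointwise limit of norms induced by disjoint families in $X$ whose supports tend to infinity. Such restrictions are admissible and satisfy (\ref{pq}). A disjoint family in $c_{00}(I)$, measured in an asymptotic norm on $I$, again induces an asymptotic norm.

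Let $N$ be asymptotic on a finite set $J$. Choose families $(x_{c,k})_{c\in J}$, successive in $k$, whose norms tend to $N$. By Ramsey's theorem, as in the construction of spreading models, we may pass to a subsequence for which all the limits
$$\widetilde N(a)=\lim_{\substack{k_1<\ldots<k_r\\ k_1\to\infty}}\Big\|\sum_{c\in J}\sum_{l\leq r}a_{c,l}\,x_{c,k_l}\Big\|$$
exist. We call $\widetilde N$ a {\em spreading extension} of $N$. It is an asymptotic norm on $J\times\N$, invariant under increasing injections of the second coordinate. It equals $N$ on each $J\times\{l\}$. On each $\{c\}\times\N$ it is $N(e_c)$ times a spreading model of a normalised block sequence.

If $N(e_c)=1$ for all $c$, then Lemmas \ref{array} and \ref{spreading}, applied to $\widetilde N$, give $N(s)\leq4KC_0|s|$. So, with $C_1=4KC_0$, every asymptotic norm $N$ and every finite disjoint family $(u_k)$ satisfy
\begin{equation}\label{upper}
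N\Big(\sum u_k\Big)\leq C_1\Big(\sum N(u_k)^2\Big)^{1/2}.
\end{equation}
The reverse inequality must therefore fail.

\begin{lemme}\label{drop}
For every $\Delta\geq1$ there is an asymptotic norm $N$ on a finite set $J$ with $N(\one_J)\leq\Delta^{-1}(\sum_cN(e_c)^2)^{1/2}$.
\end{lemme}

\pf Otherwise, by (\ref{upper}) and rescaling of the coordinates, every asymptotic norm on a finite set is within distance $\Delta C_1$ of Hilbert space. Take $F\subset X$ of finite dimension $k$ with $d(F)>2C\Delta C_1$. Then $F$ $C$-embeds into every tail of the basis.

It is standard that a $k$-dimensional subspace of a tail $2$-embeds into the span of a disjoint family in that tail, of size bounded in terms of $k$. (Perturb an Auerbach basis to finitely supported $f_1,\ldots,f_k$, and let $u$ be the sum of their coordinatewise absolute values. Then cut $u$ into pieces on which all the ratios $f_r/u$ are nearly constant.) Normalise these families and pass to a subsequence along which their sizes are constant and their norms converge. The limit is an asymptotic norm at distance at least $d(F)/(2C)$ from Hilbert space, a contradiction.\pff

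We next arrange that the coordinates can be subdivided as they could be in Hilbert space.

\begin{lemme}\label{divide}
For every $\Delta\geq1$ and $m\in\N$ there are a finite set $J$, a probability $\nu$ on $J$ with positive rational weights, and an asymptotic norm $M$ on $J\times[m]$ such that, for all $c\in J$ and $B\subset[m]$:
\begin{itemize}
\item[(a)] $M(\one_{\{c\}\times B})\leq2C_1(\nu(c)\,\#B/m)^{1/2}$;
\item[(b)] $M(\one_{\{c\}\times B})\geq\nu(c)^{1/2}/4$ if $\#B\geq m/4$;
\item[(c)] $M(\one_{J\times[m]})\leq1/\Delta$.
\end{itemize}
\end{lemme}

\pf Choose $q>2$ with $m^{1/q}>\sqrt m/2$, and then $r\geq1$ with $m^{r/q}/D_q\geq(\sqrt m/2)^r$. Let $N$ be given by Lemma \ref{drop} for the constant $2\Delta m^r$, and let $\widetilde N$ be a spreading extension. Put $\phi_c(k)=\widetilde N(\one_{\{c\}\times[m^k]})$. By (\ref{pq}), $\phi_c(r)\geq(\sqrt m/2)^r\phi_c(0)$. So there is $0\leq k_c<r$ with
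$$\phi_c(k_c+1)\geq(\sqrt m/2)\,\phi_c(k_c).$$
Cut $\{c\}\times[m^{k_c+1}]$ into $m$ intervals of equal length. Let $u_{c,1},\ldots,u_{c,m}$ be their indicators and $z_c=\sum_lu_{c,l}$. Then $\widetilde N(u_{c,l})\leq2\widetilde N(z_c)/\sqrt m$. With $\rho=(\sum_c\widetilde N(z_c)^2)^{1/2}$, we also have
$$\widetilde N\Big(\sum_cz_c\Big)\leq m^rN(\one_J)\leq\rho/(2\Delta).$$
Choose numbers $0<\kappa_c\leq2/\rho$ such that the $\nu(c)=\kappa_c^2\widetilde N(z_c)^2$ are rational with sum $1$. Let $M$ be induced by $(\kappa_cu_{c,l})$. Then (c) is clear and (a) follows from (\ref{upper}). For (b), note that $M(\one_{\{c\}\times B})$ depends only on $\#B$, and that four sets of this size cover $[m]$.\pff

\noindent{\it Proof of Proposition \ref{four} : } Let $\theta=9KC_1$ and $\Delta=\theta^4$. Apply Lemma \ref{divide} four times, obtaining $J_j,\nu_j,M_j$ from $\Delta$ and $m_j$. Here $m_1=1$, and $m_j$ is a common denominator of the weights of $\nu_1\otimes\ldots\otimes\nu_{j-1}$.

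Let $I=J_1\times\ldots\times J_4$ carry the product measure $\nu$. A {\em $j$-cell} is a subset of $I$ obtained by fixing the coordinates $j,\ldots,4$. Thus the $1$-cells are the points, and $I$ is the only $5$-cell.

Partition $[m_j]$ into sets $B_\omega$, for $\omega\in J_1\times\ldots\times J_{j-1}$, such that $\#B_\omega/m_j$ is the weight of $\omega$. The vectors $\one_{\{c\}\times B_\omega}$, measured in $M_j$, induce an asymptotic norm on $J_1\times\ldots\times J_j$. From a spreading extension of this norm take one copy for each $(j+1)$-cell $Q$, and multiply that copy by $\nu(Q)^{1/2}$. This defines an asymptotic norm $N_j$ on $I$ with the following properties.
\begin{itemize}
\item[(a$'$)] $N_j(\one_S)\leq2C_1\nu(S)^{1/2}$ if $S$ lies in a $j$-cell.
\item[(b$'$)] $N_j(\one_S)\geq\nu(Q)^{1/2}/4$ if $S$ lies in a $j$-cell $Q$ and $\nu(S)\geq\nu(Q)/4$.
\item[(c$'$)] $N_j(\one_Q)\leq C_1\nu(Q)^{1/2}/\Delta$ if $Q$ is a $k$-cell with $k>j$.
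\end{itemize}
The first two restate (a) and (b). For the third, split $Q$ into $(j+1)$-cells and use (c) and (\ref{upper}).

The four norms $\theta^{-j}N_j$ are admissible, and hence $K$-dependent. Some piece $I_k$ of the partition has measure at least $1/4$. So there is a $k$-cell $Q$ for which $S=Q\cap I_k$ has $\nu(S)\geq\nu(Q)/4$. By (a$'$) for $j>k$ and by (c$'$) for $j<k$,
$$\theta^{-j}N_j(\one_S)\leq2C_1\theta^{-k-1}\nu(Q)^{1/2}\qquad(j\neq k).$$
Comparing with (b$'$) for $N_k$, we get $1/4\leq2KC_1/\theta=2/9$. This contradiction proves the proposition.\pff

\section{Cross ratios and non isomorphic subspaces.}

For $\lambda\in[3,4]$ consider the following functionals on $\R^2$, whose norms lie between $1$ and $5$:
$$\psi_1^\lambda(x,y)=x,\quad\psi_2^\lambda(x,y)=y,\quad\psi_3^\lambda(x,y)=x-y,\quad\psi_4^\lambda(x,y)=x-\lambda y.$$
Suppose a linear automorphism carries their four kernels, in some order, onto the kernels of the $\psi_l^\mu$. By invariance of the cross ratio, $\mu$ is one of
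$$\lambda,\quad\frac1\lambda,\quad1-\lambda,\quad\frac1{1-\lambda},\quad\frac\lambda{\lambda-1},\quad\frac{\lambda-1}\lambda.$$
For $\mu\in[3,4]$ this forces $\mu=\lambda$.

Given lattice norms $\mathbf N=(N_1,\ldots,N_4)$ on $I$ and a function $\Lambda\colon I\to[3,4]$, let $Y(\mathbf N,\Lambda)$ be the completion of the finitely supported families $v=(v_i)_{i\in I}$ in $\R^2$ under
$$\|v\|=\max_{l\leq4}N_l\Big(\big(\psi_l^{\Lambda(i)}(v_i)\big)_{i\in I}\Big).$$
The coordinates form a $1$-unconditional decomposition into two dimensional spaces. Spaces of this kind were used by Ketonen \cite{k} and by Komorowski and Tomczak-Jaegermann \cite{kt} to produce subspaces without unconditional bases. We shall use $\Lambda$ to tell them apart. First we need a quantitative form of the remark above that covers degenerate matrices as well.

\begin{lemme}\label{matrix}
Let $\lambda\in[3,4]$ and $\eta>0$. Write $\varphi_j=\psi_j^\lambda$, and let $\xi_j$ be a unit vector in $\ker\varphi_j$. There is $c=c(\lambda,\eta)>0$ such that, for all $\mu\in[3,4]$ with $|\mu-\lambda|\geq\eta$ and all $2\times2$ matrices $S,T$,
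$$c\,|\tr(TS)|\leq\sum_{j=1}^4\Big(|\varphi_j(TS\xi_j)|+|\varphi_j\circ T|\,\min_l|\psi_l^\mu(S\xi_j)|\Big).$$
\end{lemme}

\pf Otherwise there are $S_k,T_k$ and $\mu_k\to\mu\neq\lambda$ such that $\tr(T_kS_k)=2$ and the right hand side tends to $0$. A $2\times2$ matrix with three distinct invariant lines is scalar. So the linear map $M\mapsto(\tr M,(\varphi_j(M\xi_j))_j)$ is injective, and it follows that $T_kS_k\to\mathrm{Id}$.

Multiplying $S_k$ and $T_k$ by reciprocal scalars, we may suppose that $|\det S_k|=1$. Put $\rho_k=\|S_k\|=\|S_k^{-1}\|$, so that $\|T_k\|/\rho_k\to1$. We pass to subsequences freely.

If $(\rho_k)$ is bounded, then $S_k\to S$ and $T_k\to S^{-1}$ for an invertible $S$. Each $S\xi_j$ then lies in the kernel of some $\psi_l^\mu$. This forces $\mu=\lambda$, a contradiction.

If $\rho_k\to\infty$, then $S_k/\rho_k\to S$ and $T_k/\rho_k\to T$, where $S$ and $T$ have rank one. At most one $j$ has $S\xi_j=0$, and at most one has $\varphi_j\circ T=0$. Take two indices $j\neq j'$ of neither kind. There are $l,l'$ with
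$$\rho_k\,\psi_l^{\mu_k}(S_k\xi_j)\to0,\qquad\rho_k\,\psi_{l'}^{\mu_k}(S_k\xi_{j'})\to0.$$
Both $\psi_l^\mu$ and $\psi_{l'}^\mu$ vanish on the range of $S$, so $l=l'$. But then
$$|\det(\xi_j,\xi_{j'})|=|\det(S_k\xi_j,S_k\xi_{j'})|\leq\rho_k\big(|\psi_l^{\mu_k}(S_k\xi_j)|+|\psi_l^{\mu_k}(S_k\xi_{j'})|\big)\to0,$$
although $\xi_j$ and $\xi_{j'}$ are independent.\pff

The point of the next lemma is that nothing is assumed about the norms $\mathbf N$. So we shall not need to know how the finite pieces of our subspaces add up inside $X$.

\begin{lemme}\label{invariant}
Let $\mathbf P=(P_1,\ldots,P_4)$ be lattice norms on a finite set $J$, and let $F=Y(\mathbf P,\lambda)$ with $\lambda$ constant. Let $Y=Y(\mathbf N,\Lambda)$, where $|\Lambda(i)-\lambda|\geq\eta$ for all $i\in I$. If $S\colon F\to Y$ and $T\colon Y\to F$ satisfy $TS=\mathrm{Id}_F$, then $P_1,\ldots,P_4$ are $K$-dependent for $K=130\|S\|\|T\|/c(\lambda,\eta)$.
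\end{lemme}

\pf Keep the notation of Lemma \ref{matrix}, and write $\psi_l^i$ for $\psi_l^{\Lambda(i)}$. Let $S_{ie}$ and $T_{ei}$, for $e\in J$ and $i\in I$, be the $2\times2$ blocks of $S$ and $T$. Put
$$\gamma_j(e)=\sum_i\Big(|\varphi_j(T_{ei}S_{ie}\xi_j)|+|\varphi_j\circ T_{ei}|\,\min_l|\psi_l^i(S_{ie}\xi_j)|\Big).$$
Since $\sum_iT_{ei}S_{ie}=\mathrm{Id}$, Lemma \ref{matrix} gives $\sum_j\gamma_j(e)\geq2c$. So $J$ has a partition $J_1,\ldots,J_4$ with $\gamma_j\geq c/2$ on $J_j$.

Fix $j$, and take $a,b\in\R^J$ with $\max_{l\neq j}P_l(a)\leq1$ and $P_j^*(b)\leq1$, where $P_j^*$ is the dual norm. It suffices to prove that
\begin{equation}\label{goal}
\sum_e|a_eb_e|\,\gamma_j(e)\leq65\|S\|\|T\|.
\end{equation}
Indeed, for $a$ supported in $J_j$, taking the supremum over $b$ then gives $P_j(a)\leq K$.

Let $(\epsilon_e)$ and $(\epsilon_e')$ be independent random signs. The vector $(\epsilon_ea_e\xi_j)_e\in F$ has norm at most $5$, because $\varphi_j(\xi_j)=0$. The functional $(\epsilon_e'b_e\varphi_j)_e\in F^*$ has norm at most $1$. Let $v$ and $f$ be their images under $S$ and $T^*$. Then $\|v\|\leq5\|S\|$ and $\|f\|\leq\|T\|$. Their coordinates are
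$$v_i=\sum_e\epsilon_ev_{ie},\qquad f_i=\sum_e\epsilon_e'f_{ie},$$
where $v_{ie}=a_eS_{ie}\xi_j$ and $f_{ie}=b_e\,\varphi_j\circ T_{ei}$. The left hand side of (\ref{goal}) equals
$$\sum_{i,e}|f_{ie}(v_{ie})|+\sum_{i,e}|f_{ie}|\min_l|\psi_l^i(v_{ie})|.$$
We estimate both sums using the Khintchine--Kahane inequality $(\sum|h_e|^2)^{1/2}\leq\sqrt2\,\E|\sum\epsilon_eh_e|$ for Euclidean vectors $h_e$.

For fixed $i$, the matrix $(f_{ie}(v_{ie'}))_{e,e'}$ has rank at most $2$. So its trace class norm is at most $\sqrt2$ times its Hilbert--Schmidt norm. Applying the inequality twice, we get
$$\sum_e|f_{ie}(v_{ie})|\leq\sqrt2\Big(\sum_{e,e'}|f_{ie}(v_{ie'})|^2\Big)^{1/2}\leq2\sqrt2\;\E|f_i(v_i)|.$$
By unconditionality $\sum_i|f_i(v_i)|\leq\|f\|\|v\|$. Hence the first sum is at most $15\|S\|\|T\|$.

For the second sum, put $u_i=\min_l\E|\psi_l^i(v_i)|$. By convexity, each restriction of $(u_i)$ to a finite set has norm at most $5\|S\|$ in all four norms $N_l$. So every finitely supported $w\in Y$ with $|w_i|\leq u_i$ for all $i$ has norm at most $25\|S\|$, whatever the directions of the $w_i$. Testing $f$ on such vectors gives
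$$\sum_i|f_i|\,u_i\leq25\|S\|\|T\|.$$
On the other hand, by the Cauchy--Schwarz inequality,
$$\sum_e|f_{ie}|\min_l|\psi_l^i(v_{ie})|\leq\Big(\sum_e|f_{ie}|^2\Big)^{1/2}\min_l\Big(\sum_e|\psi_l^i(v_{ie})|^2\Big)^{1/2}\leq2u_i\,\E|f_i|.$$
So the second sum is at most $50\|S\|\|T\|$, and (\ref{goal}) follows.\pff

\begin{prop}\label{minimalcase}
Theorem \ref{ergodic} holds for every $d_2$-minimal near Hilbert space $X$.
\end{prop}

\pf By Lemma \ref{basis} and a renorming, we may suppose that $X$ has a $1$-unconditional basis. By Proposition \ref{sum} it is enough to construct the family inside $X^4$, which we equip with the maximum norm.

For $m\in\N$ and $\epsilon=0,1$, put $\lambda_{m,\epsilon}=3+2^{-2m-\epsilon}$. Each of these numbers is at a positive distance $\eta_{m,\epsilon}$ from the set of all the others. Let $c_m=\min_\epsilon c(\lambda_{m,\epsilon},\eta_{m,\epsilon})$.

Proposition \ref{four} applies to every tail of the basis. So we can choose pairwise disjoint finite sets $I_m$ and disjoint families $(x_i^l)_{i\in I_m}$, $l=1,\ldots,4$, whose norms are not $(130m/c_m)$-dependent. We choose all vectors of stage $m+1$ to be supported after all those of stage $m$. Let $I=\bigcup_mI_m$, and let $N_l$ be the norm induced by the disjoint family $(x_i^l)_{i\in I}$.

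For $\alpha\in\ca$, let $\Lambda_\alpha$ be equal to $\lambda_{m,\alpha(m)}$ on $I_m$. Let $Y_\alpha\subset X^4$ be the closed span of the vectors
$$(x_i^1,\,0,\,x_i^3,\,x_i^4)\quad\text{and}\quad(0,\,x_i^2,\,-x_i^3,\,-\Lambda_\alpha(i)x_i^4)\qquad(i\in I).$$
Then $Y_\alpha$ is isometric to $Y(\mathbf N,\Lambda_\alpha)$. The spanning vectors depend continuously on $\alpha$, so $\alpha\mapsto Y_\alpha$ is Borel. If $\alpha E_0\beta$, then $Y_\alpha$ and $Y_\beta$ share a subspace of the same finite codimension in both, and so they are isomorphic.

Conversely, suppose that $Y_\alpha$ is isomorphic to a complemented subspace of $Y_\beta$. Take $S\colon Y_\alpha\to Y_\beta$ and $T\colon Y_\beta\to Y_\alpha$ with $TS=\mathrm{Id}$. If $\alpha(m)\neq\beta(m)$, all values of $\Lambda_\beta$ are at distance at least $\eta_{m,\alpha(m)}$ from $\lambda_{m,\alpha(m)}$. The part of $Y_\alpha$ indexed by $I_m$ is $1$-complemented. So Lemma \ref{invariant} shows that the four norms of stage $m$ are $(130\|S\|\|T\|/c_m)$-dependent. This forces $m<\|S\|\|T\|$. Hence $\alpha E_0\beta$.\pff

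It remains to put the cases together.

\smallskip
\noindent{\it Proof of Theorem \ref{ergodic} : } Suppose first that $X$ is not near Hilbert, and take the Borel family $(X_t)$ of Theorem \ref{cuellar}. If $tE_0s$, then $X_t$ and $X_s$ share a subspace of the same finite codimension in both, so they are isomorphic. The set of pairs $(t,s)$ such that $X_t$ is isomorphic to a complemented subspace of $X_s$ is analytic, and its section at each $s$ is countable. By the Kuratowski--Ulam theorem it is meagre. Let $f$ be given by Lemma \ref{meagre} and put $Y_\alpha=X_{f(\alpha)}$.

Now suppose that $X$ is near Hilbert. If it has no $d_2$-minimal subspace, use Lemma \ref{tight}. If it has one, apply Proposition \ref{minimalcase} to that subspace.\pff

\begin{thebibliography}{99}

\bibitem{a}R. Anisca: The ergodicity of weak Hilbert spaces, \emph{Proc. Amer. Math. Soc. {\bf 138} (2010)}.

\bibitem{c}W. Cuellar Carrera: Non-ergodic Banach spaces are near Hilbert, \emph{Trans. Amer. Math. Soc. {\bf 370} (2018)}, arXiv:1611.05500.

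\bibitem{crf}W. Cuellar Carrera, N. de Rancourt, V. Ferenczi: Local Banach-space dichotomies and ergodic spaces, \emph{J. Eur. Math. Soc. {\bf 25} (2023)}, arXiv:2005.06458.

\bibitem{f}V. Ferenczi: Minimal subspaces and isomorphically homogeneous sequences in a Banach space, \emph{Israel J. Math. {\bf 156} (2006)}.

\bibitem{fr}V. Ferenczi, C. Rosendal: Ergodic Banach spaces, \emph{Adv. Math. {\bf 195} (2005)}.

\bibitem{fr2}V. Ferenczi, C. Rosendal: Banach spaces without minimal subspaces, \emph{J. Funct. Anal. {\bf 257} (2009)}.

\bibitem{g}W. T. Gowers: An infinite Ramsey theorem and some Banach-space dichotomies, \emph{Ann. of Math. {\bf 156} (2002)}.

\bibitem{gm}W. T. Gowers, B. Maurey: The unconditional basic sequence problem, \emph{J. Amer. Math. Soc. {\bf 6} (1993)}.

\bibitem{ke}A. Kechris: Classical descriptive set theory, \emph{Springer, New York (1995)}.

\bibitem{k}T. Ketonen: On unconditionality in $L_p$ spaces, \emph{Ann. Acad. Sci. Fenn. Ser. A I Math. Dissertationes {\bf 35} (1981)}.

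\bibitem{kt}R. Komorowski, N. Tomczak-Jaegermann: Banach spaces without local unconditional structure, \emph{Israel J. Math. {\bf 89} (1995)}. Erratum, \emph{Israel J. Math. {\bf 105} (1998)}.

\bibitem{kw}S. Kwapie\'n: Isomorphic characterizations of inner product spaces by orthogonal series with vector valued coefficients, \emph{Studia Math. {\bf 44} (1972)}.

\bibitem{lt}J. Lindenstrauss, L. Tzafriri: Classical Banach spaces I, \emph{Springer, Berlin (1977)}.

\bibitem{p}G. Pisier: Factorization of linear operators and geometry of Banach spaces, \emph{CBMS Regional Conference Series {\bf 60}, Amer. Math. Soc. (1986)}.

\bibitem{rk}N. de Rancourt, O. Kurka: The ergodicity of Orlicz sequence spaces, arXiv:2501.17756.

\bibitem{r}C. Rosendal: Incomparable, non isomorphic and minimal Banach spaces, \emph{Fund. Math. {\bf 183} (2004)}, arXiv:math/0407111.

\end{thebibliography}
\end{document}
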